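\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cC{\mathcal C}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cA{\mathcal A}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Toep}{Toep}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\def\endpf{\hfill$\Box$\medskip}

\begin{document}

\title{\bf A Kreiss Matrix Theorem in a Half-Space and Well-posedness of Difference Schemes with Boundary Control and Observation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a constant coefficient difference scheme in a half-space is $\ell^2$-stable if and only if it satisfies the Kreiss resolvent condition. We also prove that stability in the sense of Gustafsson, Kreiss and Sundstr\"om is equivalent to the semigroup estimate for arbitrary initial data. This answers in general two questions that go back to Trefethen, Kreiss and Wu. The scheme may be a system, multistep or implicit, in any dimension. Both results follow from an extension of the Kreiss matrix theorem to perturbed block Toeplitz operators, which also applies to first order differential systems.
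\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. Primary 65M12; Secondary 47B35, 93C25, 35L50.

\medskip
\noindent{\bf Key Words}. Kreiss condition, well-posed linear system, admissible observation operator, numerical boundary condition.

\section{Introduction}

Let $H=\ell^2(\N_0\times\Z^{d-1};\C^N)$. A \emph{difference operator} on $H$ has the form
$$(Lu)_j=\sum_{|\ell|\le m}A_{j_1,\ell}\,u_{j+\ell},$$
where the matrices $A_{j_1,\ell}$ are independent of $j_1$ for $j_1\ge m$, and $u_j=0$ if $j_1<0$. Fix integers $r,p,s\ge0$. Let $U$ and $\widetilde U$ be the subspaces of sequences supported in $j_1<r$ and in $j_1<r+p$, respectively. Let $B:U\to H$ be the inclusion and $\cC:H\to\widetilde U$ the orthogonal projection. Given difference operators $L_0,\dots,L_{s+1}$, consider the scheme
\begin{equation}\label{scheme}
\left\{\begin{array}{ll}
\displaystyle\sum_{\sigma=0}^{s+1}L_\sigma u^{n+\sigma}=F^{n+s+1}+Bg^{n+s+1},& n\ge0,\\[2mm]
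u^n=f^n,&0\le n\le s.
\end{array}\right.
\end{equation}
The rows $j_1<r$ contain the numerical boundary conditions. The boundary datum $g^n\in U$ is the control, the trace $\cC u^n$ is the observation, and $F^n\in U^\perp$ is an interior source. We put $F^n=g^n=0$ for $n\le s$. Mesh ratios are fixed, so the step size does not appear. Our only standing assumption is solvability: $L_{s+1}$ is invertible.

The theory of Gustafsson, Kreiss and Sundstr\"om \cite{GKS} uses the Laplace transform in time. It leads to the following notion, which involves zero initial data only.

\begin{definition}
The scheme \eqref{scheme} is strongly stable if there is $K$ such that, for $f=0$ and all $\tau>1$,
\begin{equation}\label{gks}
\sum_n\tau^{-2n}\Big(\frac{\tau-1}{\tau}\|u^n\|^2+\|\cC u^n\|^2\Big)
\le K\sum_n\tau^{-2n}\Big(\frac{\tau}{\tau-1}\|F^n\|^2+\|g^n\|^2\Big).
\end{equation}
\end{definition}

One would like an estimate at each time and for all initial data. This is the semigroup estimate, or, in the language of \cite{Salamon,Lu}, well-posedness of the control system.

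\begin{definition}
The scheme \eqref{scheme} is well-posed if there is $C$ such that, for all data and all $n$,
\begin{equation}\label{wp}
\|u^n\|^2+\sum_{k\le n}\|\cC u^k\|^2\le C\Big[\sum_{\sigma=0}^s\|f^\sigma\|^2+\Big(\sum_{k\le n}\|F^k\|\Big)^2+\sum_{k\le n}\|g^k\|^2\Big].
\end{equation}
\end{definition}

Two questions go back to Trefethen \cite{Tref} and to Kreiss and Wu \cite{KW}; see the discussions in \cite{Cou2,CF}. Does strong stability imply \eqref{wp}? For homogeneous boundary conditions, does the weaker Kreiss resolvent condition already imply that the solutions are uniformly bounded? For matrices of a fixed size, the second implication is the Kreiss matrix theorem \cite{Kreiss}. It fails for general Hilbert space operators \cite{STW}.

Positive answers are known under structural hypotheses. For the first question, Wu \cite{Wu} treated one-step schemes in one dimension. Coulombel and Gloria \cite{CG} treated multidimensional one-step schemes that are contractive on the whole lattice. Coulombel treated multistep schemes without glancing modes \cite{Cou1}, scalar multistep schemes with separated modes \cite{Cou2}, and smoothly crossing modes \cite{Cou3}. For the second question, Coulombel and Faye \cite{CF} proved power boundedness for a class of dissipative schemes in one dimension with simple eigenvalues on the unit circle. To our knowledge, both questions have remained open in general.

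We answer both affirmatively (Theorem \ref{th-scheme}). No symmetry, dissipation, multiplicity or noncharacteristic condition is needed.

Our argument shares the framework of well-posed systems with, and partly resembles, L\"u's treatment of stochastic boundary control systems \cite{Lu}. There, admissibility of the boundary operators for the unperturbed dynamics is transferred to the full equation by variation of constants, and boundary traces are estimated after lifting the state by $A^{-1}$. We take the scheme on the whole lattice as the unperturbed dynamics. Its boundary operators need not be admissible, because of glancing waves. After lifting by a suitable resolvent, however, they are admissible on every frequency window that avoids a set of bounded cardinality. A square function estimate then joins the windows. The uniformity of all constants comes from semi-algebraic geometry.

Section \ref{s2} proves the operator theorem behind our results. Sections \ref{s3} and \ref{s4} apply it to difference schemes and to differential systems. Section \ref{s5} lists some remaining problems.

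\section{Formulation and proof of the Kreiss theorem on a half-line}\label{s2}

\subsection{Rational operators}

Let $X=\ell^2(\N_0;\C^N)$ and $X_0=\ell^2(\Z;\C^N)$. Let $J:X\to X_0$ be extension by zero, and let $P=J^*$. A vector or matrix function on the unit circle $\T$ has \emph{degree at most $k$} if it is a polynomial divided by a scalar polynomial without zeros on $\T$, both of degree at most $k$. The degree of a sequence $f$ is that of $\hat f(w)=\sum f_jw^j$. For a matrix function $a$, let $M_a$ be the operator $\hat f\mapsto a\hat f$ on $X_0$, and put $\Toep(a)=PM_aJ$.

\begin{definition}
An operator $T$ on $X$ belongs to $\cR_m$ if $N\le m$ and
$$T=\Toep(a)+\sum_{i=1}^m\la\,\cdot\,,c_i\ra b_i,$$
where $a$, $b_i$ and $c_i$ have degree at most $m$. We call $a$ the symbol of $T$.
\end{definition}

\begin{theorem}\label{th-main}
Let $T\in\cR_m$ have its spectrum in the closed unit disc, and assume that
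\begin{equation}\label{kreiss}
\|(z-T)^{-1}\|\le\frac{K}{|z|-1},\qquad |z|>1.
\end{equation}
Then $\sup_n\|T^n\|\le C(m,K)$.
\end{theorem}

In this section, the constants $C$ and the word ``bounded'', when applied to ranks, degrees and cardinalities, refer to bounds depending only on $m$ and $K$. An operator is \emph{rational} if it lies in $\cR_{m'}$ with $m'$ bounded. It is \emph{elementary} if it has bounded rank and if its range and that of its adjoint consist of sequences of bounded degree. By Kronecker's theorem, the Hankel operators $(I-JP)M_aJ$ and $PM_a(I-JP)$ are elementary. Hence $M_a$ is rational once $X_0$ is identified with $\ell^2(\N_0;\C^{2N})$ by $f\mapsto(f_j,f_{-1-j})_{j\ge0}$.

We use the Tarski--Seidenberg theorem and the following facts \cite{BCR,vdD}. In a semi-algebraic family, subsets of the line have a bounded number of components. Functions of one variable in such a family satisfy nonzero polynomial equations of bounded degree. Between a bounded number of points, they are continuous and either strictly monotone or constant. Finally, a real semi-algebraic function of $t>0$ is $O(t^{-\nu})$ as $t\to0$, for some $\nu$.

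\begin{lemma}\label{l-alg}
Sums, products, adjoints and (when they exist) inverses of rational operators are rational. Let $W$ be obtained by a fixed sequence of these operations, and let $f,g$ have bounded degree. Then the set of coefficients for which $W$ is defined is semi-algebraic, and $\la Wf,g\ra$, $\|Wf\|$ and $\|W\|$ are semi-algebraic functions of all the coefficients.
\end{lemma}

{\it Proof}\,: Rational operators map sequences of bounded degree to sequences of bounded degree, and $\Toep(a)\Toep(b)-\Toep(ab)$ is elementary. This handles products. Sums and adjoints are clear.

Let $W$ be rational with symbol $a$, let $w\in\T$, and let $|v|=1$. The unit vectors $f_t=(\sqrt{1-t^2}\,t^j\bar w^jv)_{j\ge0}$ have degree one and tend weakly to zero as $t\uparrow1$, while $\hat f_t$ concentrates at $w$. Therefore
\begin{equation}\label{symbol}
\|Wf_t\|\to|a(w)v|.
\end{equation}
If $a$ is invertible on $\T$, put $W'=\Toep(a^{-1})$. Then $Z_1=I-W'W$ and $Z_2=I-WW'$ are elementary, and $\ker W\subset\ran Z_1$. If $W$ is invertible, then so is $a$ by \eqref{symbol}, and $W^{-1}=W'+Z_1W'+Z_1W^{-1}Z_2$ is rational.

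Next, $\|W\|$ is the supremum of $\|Wf\|$ over unit vectors of bounded degree. If $\|W\|=\max_\T\|a\|$, this follows from \eqref{symbol}. Otherwise $\|W\|>\max_\T\|a\|$, so $W^*W-\|W\|^2$ has an invertible symbol and a nontrivial kernel. That kernel consists of sequences of bounded degree.

For $W\in\cR_m$, the number $\la Wf,g\ra$ is built from integrals of rational functions over $\T$. It is semi-algebraic by the residue theorem. A relation $Wf=f'$ can be tested against vectors $g$ of bounded degree, and $W^{-1}f=f'$ means $Wf'=f$. Invertibility means that $\|WW''-I\|=\|W''W-I\|=0$ for some rational $W''$. Tarski--Seidenberg now gives the assertions.
\endpf

In particular, the operators satisfying the hypotheses of Theorem \ref{th-main} form a semi-algebraic family. We fix such a $T$, with symbol $a$, and write
$$T_0=M_a,\qquad R(z)=(z-T)^{-1},\qquad R_0(z)=(z-T_0)^{-1},\qquad \zeta_y=(1+y)\zeta\quad(\zeta\in\T,\ y>0).$$

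\subsection{The whole-line operator and the reflected part}

By \eqref{symbol}, every matrix $a(w)$ satisfies \eqref{kreiss}, and hence so does $T_0$. The Kreiss matrix theorem \cite{Kreiss} gives Hermitian matrices $S(w)$ with $C^{-1}\le S(w)\le C$ and $a(w)^*S(w)a(w)\le S(w)$. The set of such pairs $(w,S)$ is compact, so $S$ can be chosen Borel. Thus $T_0$ is a contraction for a Hilbert norm equivalent to the given one, with constant $C$.

By the unitary dilation theorem, for each $f\in X_0$ there is a measure $\mu_f\ge0$ on $\T$, of mass at most $C\|f\|^2$, such that
\begin{equation}\label{dil}
\|\varphi(T_0)f\|^2\le\int_\T|\varphi|^2d\mu_f
\end{equation}
for all $\varphi$ holomorphic near the closed disc. In particular, $y\|R_0(\zeta_y)f\|^2$ is dominated by the Poisson integral of $\mu_f$. Hence, for $0<y\le1$,
\begin{equation}\label{poisson}
y\int_\T\|R_0(\zeta_y)f\|^2|d\zeta|\le C\|f\|^2,\qquad y\|R_0(\zeta_y)f\|^2\le C\mathcal M\mu_f(\zeta),
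\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The same statements hold for $T_0^*$. We shall often use the resolvent identity in the form
\begin{equation}\label{phi}
R_0(z)=\Phi(z,z')R_0(z'),\qquad\Phi(z,z')=I+(z'-z)R_0(z).
\end{equation}
The two factors commute, and $\|\Phi(z,z')\|\le1+K|z-z'|/(|z|-1)$.

The operators $\Gamma_1=JT-T_0J$ and $\Gamma_2=TP-PT_0$ are elementary. They satisfy
\begin{equation}\label{duh}
JR-R_0J=R_0\Gamma_1R,\qquad RP-PR_0=R\Gamma_2R_0.
\end{equation}
It follows that
\begin{equation}\label{refl}
D(z):=JR(z)P-R_0(z)JP=R_0(z)\Theta(z)R_0(z),\qquad\Theta(z)=\Gamma_1P+\Gamma_1R(z)\Gamma_2.
\end{equation}
Clearly $\|D(z)\|\le2K/(|z|-1)$. Moreover $\ran\Theta(z)\subset V$ and $\ran\Theta(z)^*\subset V_*$, where
$$V=\ran\Gamma_1,\qquad V_*=\ran J\Gamma_1^*+\ran\Gamma_2^*.$$
These spaces have bounded dimension and consist of sequences of bounded degree.

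\begin{proposition}\label{p-sing}
There is a nonempty set $\Sigma\subset\T$ of bounded cardinality with the following property. Put $\delta(\zeta)=\frac15\dist(\zeta,\Sigma)$. If $0<y\le\rho\le\delta(\zeta)$, then
\begin{align}
y\|R_0(\zeta_y)b\|^2&\le C\rho\|R_0(\zeta_\rho)b\|^2,\qquad b\in V,\label{Pa}\\
y\|R_0(\zeta_y)^*b\|^2&\le C\rho\|R_0(\zeta_\rho)^*b\|^2,\qquad b\in V_*,\label{Pb}\\
\|R_0(\zeta_\rho)\Theta(\zeta_y)R_0(\zeta_\rho)\|&\le C/\rho.\label{Pc}
\end{align}
\end{proposition}

{\it Proof}\,: Enlarging $\Sigma$ does no harm, so we may treat the three estimates separately.

{\bf Step 1}. For $0<\rho\le1$, let $\beta(\zeta,\rho)\in[0,\infty]$ be the least constant for which \eqref{Pa} holds for all $b\in V$ and $0<y\le\rho$. By \eqref{phi}, there is $C_1\ge1$ such that
\begin{equation}\label{beta1}
\beta(\zeta,\rho')\le C_1\beta(\zeta,\rho)\qquad\text{for }\rho/4\le\rho'\le\rho.
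\end{equation}
We claim that, for every arc $I$ with $|I|\ge\rho$ and every $t>0$,
\begin{equation}\label{beta2}
|\{\zeta\in I:\beta(\zeta,\rho)>t\}|\le C_0|I|/t.
\end{equation}
By subdivision we may assume that $|I|\le2\rho$. Choose $\zeta^0\in I$, put $z_0=\zeta^0_\rho$, and let $(e_i)$ be an orthonormal basis of $R_0(z_0)V$. For $\zeta\in I$, $y\le\rho$ and $b\in V$, \eqref{phi} gives
$$\|R_0(\zeta_y)b\|\le\Big(1+C\rho\sum_i\|R_0(\zeta_y)e_i\|\Big)\|R_0(z_0)b\|,\qquad\|R_0(z_0)b\|\le C\|R_0(\zeta_\rho)b\|.$$
By \eqref{poisson}, $\beta(\zeta,\rho)\le C+C\rho\sum_i\mathcal M\mu_{e_i}(\zeta)$. The weak type inequality for $\mathcal M$ proves \eqref{beta2}.

{\bf Step 2}. Put $A=2C_0C_1$ and
$$h(\zeta)=\inf\big(\{\rho\in(0,1]:\beta(\zeta,\rho)>A\}\cup\{1\}\big).$$
By Lemma \ref{l-alg}, $h$ is semi-algebraic in $\zeta$ and in the coefficients of $T$. Choose $\Sigma\ne\emptyset$ of bounded cardinality so that $h$ is continuous, and strictly monotone or constant, on each arc of $\T\setminus\Sigma$.

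Suppose that $h=0$ on such an arc. For each $\zeta$ in it, the semi-algebraic set $\{\rho:\beta(\zeta,\rho)>A\}$ contains all small $\rho$. By Fatou's lemma this contradicts \eqref{beta2}. Hence $h>0$ off $\Sigma$.

Suppose next that $\rho_0=h(\zeta^0)<\frac14\dist(\zeta^0,\Sigma)$ for some $\zeta^0$. By monotonicity, $0<h\le\rho_0$ on an arc of length $4\rho_0$ starting at $\zeta^0$. Split this arc into the arcs
$$I_k=\{2^{-k-1}\rho_0<h\le2^{-k}\rho_0\},\qquad k\ge0.$$
For some $k$ we have $|I_k|\ge\rho:=2^{1-k}\rho_0$. For every $\zeta\in I_k$ there is $\rho'\in[\rho/4,\rho]$ with $\beta(\zeta,\rho')>A$. By \eqref{beta1}, $\beta(\cdot,\rho)>2C_0$ on all of $I_k$, which contradicts \eqref{beta2}.

Thus $h>\delta$ off $\Sigma$, and \eqref{Pa} holds with constant $A$. The proof of \eqref{Pb} is the same.

{\bf Step 3}. The functions $\varphi(z)=\la\Theta(z)f,g\ra$ are holomorphic in $|z|>1$. They depend only on the projections of $f$ on $V_*$ and of $g$ on $V$, so they form a semi-algebraic family. On $(1,\infty)$ their real and imaginary parts are algebraic of bounded degree. By the identity theorem, each $\varphi$ satisfies an irreducible polynomial equation $q(z,\varphi(z))=0$ of bounded degree.

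Let $f,g$ run through bases of $V_*$ and $V$. For each nonzero root $z$ of the leading coefficient or of the discriminant of one of the corresponding $q$, add $z/|z|$ to $\Sigma$. If $\rho\le\delta(\zeta)$, the disc $\mathcal D=\{|z-\zeta|<2\rho\}$ contains none of these roots. Therefore $\Theta$ continues holomorphically from $\mathcal D\cap\{|z|>1\}$ to $\mathcal D$. For arbitrary $f,g$, the continued function $\varphi$ still satisfies its equation. It is thus constant or takes each value a bounded number of times.

Put $\Xi(z)=R_0(\zeta_\rho)\Theta(z)R_0(\zeta_\rho)$. For $|z-\zeta_\rho|\le\rho/2$, \eqref{phi} and \eqref{refl} give
$$\|\Xi(z)\|=\|\Phi(\zeta_\rho,z)D(z)\Phi(\zeta_\rho,z)\|\le C/\rho.$$
Cartwright's theorem \cite[Theorem 2.3]{Hayman} states that a $k$-valent holomorphic function $\sum a_nz^n$ on the unit disc is bounded by $C(k)(1-|z|)^{-2k}\max_{n\le k}|a_n|$. Apply it to $\la\Xi(z)f,g\ra$, after a M\"obius map of $\mathcal D$ onto the unit disc that sends $\zeta_\rho$ to $0$. With Cauchy's estimates, this gives $\|\Xi(z)\|\le C/\rho$ for $|z-\zeta|\le\rho$, and \eqref{Pc} follows. The use of bounded valence for such doubling estimates is as in \cite{RY}.
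\endpf

\subsection{Admissible observation operators}

We use Harper's theorem \cite{Harper}, the discrete version of a theorem of Jacob and Partington \cite{JP}. If $W$ is a Hilbert space contraction and $\ell$ is a bounded linear functional, then
\begin{equation}\label{harper}
\sum_{n\ge0}|\ell W^nf|^2\le C\|f\|^2\sup_{|z|>1}(|z|^2-1)\|\ell(z-W)^{-1}\|^2.
\end{equation}
The constant is absolute, since otherwise a weighted direct sum would contradict the qualitative statement. Hence \eqref{harper} holds for $W=T_0$.

In the next two propositions, $I$ is an arc with $|I|\le\rho$ on which $\delta\ge\rho$. We fix $\zeta^0\in I$ and put $z_0=\zeta^0_\rho$.

\begin{proposition}\label{p-adm}
If $e\in R_0(z_0)^*V_*$ is a unit vector and $0<y\le\rho/2$, then
$$\int_I|\la R_0(\zeta_y)f,e\ra|^2|d\zeta|\le C\rho^{-1}\|f\|^2,\qquad f\in X_0.$$
\end{proposition}

{\it Proof}\,: We first show that, for all $\zeta\in\T$ and $0<y\le\rho/2$,
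\begin{equation}\label{weiss1}
y\|R_0(\zeta_y)^*e\|^2\le\frac{C}{\min\{\rho,\delta(\zeta)+y\}}.
\end{equation}
If $y\ge\delta(\zeta)$, this follows from the Kreiss condition for $T_0$. Otherwise put $z=\zeta_y$ and $\rho'=\min\{\rho,\delta(\zeta)\}$, and write $e=R_0(z_0)^*b$ with $b\in V_*$. We have $|z-z_0|\ge\rho/2$ and $|\zeta_{\rho'}-z_0|\le3|z-z_0|$. By \eqref{Pb} and \eqref{phi},
$$\|R_0(z)^*b\|\le C\sqrt{\rho'/y}\,\big(1+|z-z_0|/\rho'\big).$$
Since $\overline{(z_0-z)}\,R_0(z)^*e=R_0(z)^*b-e$, we obtain $\|R_0(z)^*e\|\le C(\rho'y)^{-1/2}$. This proves \eqref{weiss1}.

To remove the singular frequencies, put
$$\chi(\lambda)=\prod_{\omega\in\Sigma}\frac{\lambda-\omega}{\lambda-\omega_\rho},\qquad\ell=\la\chi(T_0)\,\cdot\,,e\ra.$$
On $|\lambda|\le1+\rho/2$ we have $|\chi|\le C$ and $|\chi'|\le C/\rho$. Apply \eqref{dil} to the divided difference of $\chi$. For $y\le\rho/2$, this gives
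\begin{equation}\label{cut}
\|\chi(T_0)R_0(\zeta_y)-\chi(\zeta_y)R_0(\zeta_y)\|\le C/\rho.
\end{equation}
Also $|\chi(\zeta_y)|\le C\min\{\rho,\delta(\zeta)+y\}/\rho$. Together with \eqref{weiss1}, these estimates yield
$$(|z|^2-1)\|\ell R_0(z)\|^2\le C/\rho$$
for $1<|z|\le1+\rho/2$. For larger $|z|$ the same bound follows from the Kreiss condition. By \eqref{harper} and Parseval's identity,
$$\int_\T|\ell R_0(\zeta_y)f|^2|d\zeta|\le C\rho^{-1}\|f\|^2.$$
Finally $|\chi(\zeta_y)|\ge1/C$ for $\zeta\in I$. Using \eqref{cut} and $|I|\le\rho$, we obtain the assertion.
\endpf

\begin{proposition}\label{p-loc}
For $0<y\le\rho/2$ and $f\in X$,
$$y\int_I\|R(\zeta_y)f\|^2|d\zeta|\le C\|f\|^2.$$
\end{proposition}

{\it Proof}\,: Let $\Pi$ and $\Pi_*$ be the orthogonal projections onto $R_0(z_0)V$ and $R_0(z_0)^*V_*$. For $z=\zeta_y$ with $\zeta\in I$,
$$D(z)=\big[\Phi(z,z_0)\Pi\big]\,\big[R_0(z_0)\Theta(z)R_0(z_0)\big]\,\big[\Pi_*\Phi(z,z_0)\big].$$
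By \eqref{Pa}, \eqref{Pc} and \eqref{phi}, the first two factors have norms at most $C\sqrt{\rho/y}$ and $C/\rho$. Hence
$$y\|D(z)Jf\|^2\le C\rho^{-1}\|f\|^2+C\rho\|\Pi_*R_0(z)Jf\|^2.$$
Integrate over $I$, and apply Proposition \ref{p-adm} to an orthonormal basis of $\ran\Pi_*$. Since $JRf=R_0Jf+DJf$, the result follows from \eqref{poisson}.
\endpf

\subsection{A square function estimate}

Simply adding the estimates of Proposition \ref{p-loc} would lose a factor $\log(1/y)$. The next result avoids this loss. For $\omega\in\T$ and $0<\rho\le1$, put
$$\psi_{\omega,\rho}(\lambda)=\frac{\rho\omega(\omega-\lambda)}{(\omega_\rho-\lambda)^2}.$$
Then $\psi_{\omega,\rho}(T)=Q-Q^2$, where $Q=\rho\omega R(\omega_\rho)$.

\begin{proposition}\label{p-sq}
For $\omega\in\T$ and $f\in X$,
$$\int_0^1\|\psi_{\omega,\rho}(T)f\|^2\frac{d\rho}\rho\le C\|f\|^2.$$
\end{proposition}

{\it Proof}\,: Replacing $T$ by $\bar\omega T$, we may take $\omega=1$. Write $Q_\rho=\rho R(1+\rho)$ and $G_\rho=Q_\rho-Q_\rho^2$. Then $\|Q_\rho\|\le K$ and $\|G_\rho\|\le K+K^2$.

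{\bf Step 1}. Suppose that $\|e\|=1$ and that $\|G_\rho e\|\ge t>0$ for all $\rho\in[\rho_-,\rho_+]$. We show that $\rho_+/\rho_-$ is bounded in terms of $t$ and $K$. This is a quantitative mean ergodic statement, proved by a triangular truncation argument (cf.\ \cite{KP}).

The resolvent identity gives
$$Q_\rho Q_{\rho'}-Q_\rho=\frac{\rho}{\rho'-\rho}(Q_\rho-Q_{\rho'}).$$
Consequently, if $n\ge2$ and $\rho\le\rho'/n$, then
$$\|G_\rho Q_{\rho'}-G_\rho\|+\|G_{\rho'}Q_\rho\|\le C/n.$$
Assume that $\rho_+/\rho_-\ge n^{2n+1}$, and put $\rho_k=\rho_+n^{-k}$. For $1\le j,k\le n$, let
$$u_k=Q_{\rho_{2k}}e,\qquad x_j=G_{\rho_{2j+1}}^*\xi_j,$$
where $\|\xi_j\|=1$ and $\la G_{\rho_{2j+1}}e,\xi_j\ra\ge t$. Then $\mathrm{Re}\la u_k,x_j\ra\ge t-C/n$ for $k\le j$, and $|\la u_k,x_j\ra|\le C/n$ for $k>j$. The matrix $((j-k+\frac12)^{-1})$ has norm at most $\pi$, by Hilbert's inequality. Therefore
$$t\log n!-Cn\le\mathrm{Re}\sum_{j,k=1}^n\frac{\la u_k,x_j\ra}{j-k+\frac12}\le Cn.$$
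This is false when $n$ is large in terms of $t$ and $K$.

{\bf Step 2}. We claim that, for unit vectors $e$ of bounded degree,
\begin{equation}\label{l1}
\int_0^1\|G_\rho e\|\frac{d\rho}\rho\le C.
\end{equation}
Let $\Lambda(t)\ge1$ be the supremum of the ratios $\rho_+/\rho_-$ in Step 1, taken over all such $e$ and all $T$ as in Theorem \ref{th-main}. (If there is no such interval, put $\Lambda(t)=1$.) This function is nonincreasing. It is finite by Step 1 and semi-algebraic by Lemma \ref{l-alg}. Hence $\Lambda(t)\le Ct^{-\nu}$ for $0<t\le K+K^2$, with $\nu=\nu(m,K)$.

The set $\{\rho:\|G_\rho e\|\ge t\}$ has a bounded number of components. Its measure for $d\rho/\rho$ is therefore at most $C\log\Lambda(t)$. Integration in $t$ gives \eqref{l1}. Since $T_0$ is also rational and satisfies \eqref{kreiss}, the estimate \eqref{l1} holds for $T_0$ as well.

{\bf Step 3}. Put $\Delta_\rho=JG_\rho-\psi_{1,\rho}(T_0)J$. By \eqref{duh},
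$$JR^2-R_0^2J=R_0\Gamma_1R^2+R_0^2\Gamma_1R.$$
Thus $\Delta_\rho$ is elementary, and $\|\Delta_\rho\|\le C$. For fixed $\rho'$, let $(e_i)$ be an orthonormal basis of $\ran\Delta_{\rho'}^*$. By Step 2,
$$\int_0^1\|\Delta_\rho\Delta_{\rho'}^*\|\frac{d\rho}\rho\le C\sum_i\int_0^1\|\Delta_\rho e_i\|\frac{d\rho}\rho\le C.$$
The kernel $\|\Delta_\rho\Delta_{\rho'}^*\|$ is symmetric. Schur's test therefore gives
$$\Big\|\int_0^1\Delta_\rho^*v(\rho)\frac{d\rho}\rho\Big\|^2\le C\int_0^1\|v(\rho)\|^2\frac{d\rho}\rho$$
for $v$ with compact support in $(0,1]$. By duality, $\int_0^1\|\Delta_\rho f\|^2d\rho/\rho\le C\|f\|^2$.

It remains to estimate $\psi_{1,\rho}(T_0)Jf$. For $\lambda\in\T\setminus\{1\}$ we have
$$|\psi_{1,\rho}(\lambda)|\le\min\{\rho/|1-\lambda|,\ |1-\lambda|/\rho\},$$
and $\psi_{1,\rho}(1)=0$. The required bound follows from \eqref{dil}.
\endpf

\subsection{Power boundedness}

{\it Proof of Theorem \ref{th-main}}\,: Fix $0<y\le1$. For $\omega\in\Sigma$ and $2y\le\rho\le1$, let
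$$\Omega_{\omega,\rho}=\{\zeta\in\T:\delta(\zeta)\ge\rho,\ |\zeta-\omega|\le10\rho\}.$$
This set is a union of a bounded number of arcs to which Proposition \ref{p-loc} applies. If $z=\zeta_y$ with $\zeta\in\Omega_{\omega,\rho}$, then $5\rho\le|z-\omega|\le11\rho$, so $|\psi_{\omega,\rho}(z)|\ge1/C$. Apply twice the identity
$$R(z)Q=\frac{\rho\omega}{\omega_\rho-z}\big(R(z)-R(\omega_\rho)\big),\qquad Q=\rho\omega R(\omega_\rho).$$
This gives $\|R(z)\psi_{\omega,\rho}(T)-\psi_{\omega,\rho}(z)R(z)\|\le C/\rho$. Proposition \ref{p-loc}, applied to the vector $\psi_{\omega,\rho}(T)f$, now yields
\begin{equation}\label{window}
y\int_{\Omega_{\omega,\rho}}\|R(\zeta_y)f\|^2|d\zeta|\le C\|\psi_{\omega,\rho}(T)f\|^2+C\frac y\rho\|f\|^2.
\end{equation}

If $\delta(\zeta)>4y$ and $\omega$ is a point of $\Sigma$ nearest to $\zeta$, then $\zeta\in\Omega_{\omega,\rho}$ for all $\rho\in[\delta(\zeta)/2,\delta(\zeta)]$. Integrate \eqref{window} against $d\rho/\rho$, sum over $\omega$, and use Proposition \ref{p-sq}. The remaining set $\{\delta\le4y\}$ has measure at most $Cy$, and on it we use \eqref{kreiss}. We obtain
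$$y\int_\T\|R(\zeta_y)f\|^2|d\zeta|\le C\|f\|^2.$$
With $y=1/(n+1)$, Parseval's identity gives $\sum_{k=0}^n\|T^kf\|^2\le C(n+1)\|f\|^2$. The same holds for $T^*$. We conclude by a standard argument:
$$(n+1)|\la T^nf,g\ra|=\Big|\sum_{k=0}^n\la T^kf,(T^*)^{n-k}g\ra\Big|\le C(n+1)\|f\|\|g\|.$$
\endpf

\section{Well-posedness of difference schemes}\label{s3}

Put $L(z)=\sum_{\sigma=0}^{s+1}z^\sigma L_\sigma$.

\begin{theorem}\label{th-scheme}
Assume that $L_{s+1}$ is invertible.
\begin{enumerate}
\item[(i)] The solutions of \eqref{scheme} with $F=g=0$ satisfy $\sup_n\|u^n\|\le C\sum_\sigma\|f^\sigma\|$ if and only if $L(z)$ is invertible for $|z|>1$ and
$$\sup_{1<|z|\le2}(|z|-1)\|L(z)^{-1}\|<\infty.$$
\item[(ii)] The scheme \eqref{scheme} is well-posed if and only if it is strongly stable.
\end{enumerate}
\end{theorem}

{\it Proof}\,: Throughout, $y=|z|-1$.

{\bf Step 1}. Let $E,A$ be difference operators with $E$ invertible, and suppose that $T=E^{-1}A$ satisfies \eqref{kreiss}. We claim that $T$ is power bounded.

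The Fourier transform in $(j_2,\dots,j_d)$ decomposes $E$ and $A$ into operators $E(\eta)$ and $A(\eta)$ on $X$. These are norm continuous in $\eta\in\T^{d-1}$, and each is a banded Toeplitz operator modified in a fixed finite corner. By continuity, invertibility and \eqref{kreiss} pass to every $\eta$. By Lemma \ref{l-alg}, $E(\eta)^{-1}A(\eta)\in\cR_{m'}$ with $m'$ independent of $\eta$. Theorem \ref{th-main} proves the claim.

If the spectrum lies in the closed disc, it is enough to check \eqref{kreiss} for $y\le1$. For larger $y$, apply the maximum principle to $z(z-T)^{-1}$.

{\bf Step 2}. With $x^n=(u^{n+s},\dots,u^n)$, the scheme becomes
$$Ex^{n+1}=Ax^n+\iota(F^{n+s+1}+Bg^{n+s+1}).$$
Here $E=\mathrm{diag}(L_{s+1},I,\dots,I)$, $A$ is the companion operator, and $\iota$ is the inclusion into the first component. Consider the equation $(zE-A)x=\varphi+\iota Bg$ for $x=(x_0,\dots,x_s)$. Its last $s$ rows are $zx_i-x_{i-1}=\varphi_i$. Eliminating $x_0,\dots,x_{s-1}$, we see that $zE-A$ is invertible if and only if $L(z)$ is. For $0<y\le1$ we also obtain
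\begin{equation}\label{elim}
x_i=z^{s-i}x_s+O(\|\varphi\|),\qquad L(z)x_s=Bg+O(\|\varphi\|).
\end{equation}
Thus the resolvent condition in (i) implies \eqref{kreiss} for $E^{-1}A$, and Step 1 applies. The converse in (i) follows from the Neumann series for $(z-E^{-1}A)^{-1}$.

{\bf Step 3}. Assume \eqref{gks}. For $f=0$ we have $u^n=\sum_{k\le n}G_{n-k}(F^k+Bg^k)$, where $\sum_nG_nz^{-n}=z^{s+1}L(z)^{-1}$ for large $|z|$. Data supported at a single time show that $\|G_n\|=O(\tau^n)$ for every $\tau>1$. Hence $L(z)$ is invertible for all $|z|>1$. By Plancherel's theorem, \eqref{gks} passes to this transfer function. Since $H=U^\perp\oplus U$, it follows that
$$y\|u\|^2+\|\cC u\|^2\le C(y^{-1}\|h\|^2+\|g\|^2)$$
whenever $0<y\le1$ and $L(z)u=h+Bg$ with $h\in H$, $g\in U$. Let $\cC$ act componentwise on $x$. By \eqref{elim},
\begin{equation}\label{res}
y\|x\|^2+\|\cC x\|^2\le C(y^{-1}\|\varphi\|^2+\|g\|^2)\quad\text{if }(zE-A)x=\varphi+\iota Bg.
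\end{equation}

{\bf Step 4}. We adjoin the past outputs and the future inputs to the state, as in the Lax--Phillips model of a well-posed system \cite{SW}. On $\ell^2(\N_0;\widetilde U^{s+1})\oplus H^{s+1}\oplus\ell^2(\N_0;U)$, define
$$\cT(v,x,w)=\big((\cC x,v_0,v_1,\dots),\ E^{-1}(Ax+\iota Bw_0),\ (w_1,w_2,\dots)\big).$$
Regard the indices of $v$ and $w$ as the variable $j_1$. Then $\cT$ has the form considered in Step 1, with a larger $N$.

For $|z|>1$, the system $(z-\cT)(v,x,w)=(v',x',w')$ is triangular and uniquely solvable. Let $y\le1$. The last row gives $\|w\|\le\|w'\|/y$ and $\|w_0\|^2\le\|w'\|^2/y$. By \eqref{res}, the middle row gives
$$y\|x\|^2+\|\cC x\|^2\le Cy^{-1}(\|x'\|^2+\|w'\|^2).$$
The first row gives $\|v\|\le\|v'\|/y+\|\cC x\|/\sqrt y$. So $\cT$ satisfies \eqref{kreiss}, and it is power bounded by Step 1.

For $n\ge1$, let $w=(g^{s+1},\dots,g^{s+n},0,\dots)$. Then
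\begin{equation}\label{lp}
\big((\cC x^{n-1},\dots,\cC x^0,0,\dots),x^n,0\big)=\cT^n(0,x^0,w)+\sum_{k=1}^n\cT^{n-k}(0,E^{-1}\iota F^{k+s},0).
\end{equation}
This proves \eqref{wp}.

Conversely, take $f=0$ in \eqref{wp}, multiply by $(1-\tau^{-2})\tau^{-2n}$, and sum over $n$. Young's convolution inequality, applied to the term containing $F$, gives \eqref{gks}.
\endpf

\begin{remark}
The transfer to noisy equations in \cite{Lu} now applies to every strongly stable scheme. Let $W$ be a Brownian motion, let the data be square integrable and adapted, and take
$$F^k=\Delta t\,F_1u^{k-1}+F_2u^{k-1}\big[W(k\Delta t)-W((k-1)\Delta t)\big],\qquad F_1,F_2\in\mathcal L(H,U^\perp).$$
The noise terms in \eqref{lp} are orthogonal in mean square. By Gronwall's inequality, \eqref{wp} holds in mean square, without the term containing $F$, for $n\Delta t\le t_0$. The constant depends on $t_0$ but not on $\Delta t$.
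\end{remark}

\section{Well-posedness of first order systems}\label{s4}

Let $A_1,\dots,A_d$ be $N\times N$ matrices with $A_1$ invertible, and let $M$ be a matrix with $N$ columns. Consider
\begin{equation}\label{pde}
\partial_tu+\sum_{j=1}^dA_j\partial_ju=0\quad\text{in }x_1>0,\qquad Mu=0\quad\text{on }x_1=0.
\end{equation}
For $\eta=(\eta_2,\dots,\eta_d)\in\R^{d-1}$, define on $L^2(0,\infty;\C^N)$ the operator
$$\cA_\eta u=-A_1u'-i\sum_{j\ge2}\eta_jA_ju,\qquad D(\cA_\eta)=\{u\in H^1:Mu(0)=0\}.$$
Semigroup estimates for \eqref{pde} were obtained in \cite{Rauch,Audiard,Metivier} under the uniform Lopatinskii condition and structural hypotheses. The following criterion assumes neither.

\begin{theorem}
Assume that $\lambda-\cA_\eta$ is invertible and $\|(\lambda-\cA_\eta)^{-1}\|\le K/\mathrm{Re}\,\lambda$ for all $\eta$ and all $\mathrm{Re}\,\lambda>0$. Then each $\cA_\eta$ generates a $C_0$-semigroup bounded by $C(N,K)$. Consequently, the solutions of \eqref{pde} satisfy $\|u(t)\|_{L^2}\le C(N,K)\|u(0)\|_{L^2}$.
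\end{theorem}

{\it Proof}\,: Let $h>0$ and $T=(I-h\cA_\eta)^{-1}$. The identity
$$(z-T)^{-1}=z^{-1}+z^{-2}(1-z^{-1}-h\cA_\eta)^{-1}$$
shows that $T$ satisfies \eqref{kreiss} with constant $K+1$.

Testing the resolvent bound on functions supported in $(0,\infty)$, and using translation invariance, shows that
$$b(\xi)=\Big(I+ih\Big(\xi A_1+\sum_{j\ge2}\eta_jA_j\Big)\Big)^{-1}$$
exists for real $\xi$. It is rational and vanishes at infinity. Let $T_b$ be the Wiener--Hopf operator with this symbol.

The function $Tf-T_bf$ is an $L^2$ solution of the homogeneous differential equation. It is determined linearly by $M(T_bf)(0)$, which is the integral of $f$ against a matrix of decaying exponential polynomials. Thus $T-T_b$ has rank at most $N$, and its range and that of its adjoint consist of decaying exponential polynomials of order at most $N$.

Expansion in Laguerre functions identifies $L^2(0,\infty;\C^N)$ with $X$. On the Fourier side it is a M\"obius change of variable. It takes $T_b$ to a Toeplitz operator with rational symbol, and these exponential polynomials to sequences of degree bounded in terms of $N$. Hence $T\in\cR_m$ with $m=m(N)$.

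Theorem \ref{th-main} gives $\|(I-h\cA_\eta)^{-n}\|\le C(N,K)$ for all $h$, $n$ and $\eta$. The Hille--Yosida theorem and Plancherel's theorem finish the proof.
\endpf

\section{Further comments and open problems}\label{s5}

\begin{itemize}
\item {\bf The size of the constant.} Our proof gives no explicit formula for $C(m,K)$. For $N\times N$ matrices one has the bound $eKN$ \cite{Spijker}. We do not know whether $C(m,K)$ can be taken polynomial in $m$ and $K$.

\item {\bf Other geometries and variable coefficients.} We used translation invariance along the boundary to reduce the reflection to an operator of bounded rank. Corners, curved boundaries and variable coefficients are not covered.

\item {\bf Energy methods.} For matrices, the Kreiss condition also gives a Hilbert norm in which the operator is a contraction. It is natural to ask whether this holds in $\cR_m$. Such a norm would provide an energy method for every stable scheme.
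\end{itemize}

\end{document}
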